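\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\roman*)}}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\M}{\mathsf{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
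\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{Unirationality for moduli of pointed genus one curves\\ via additive covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moduli space of genus one curves with $n$ marked points is unirational for every $n$ in characteristics $2$, $3$, $5$ and $7$. This answers a question of Sawin, who had excluded all other characteristics. More generally, we determine all pairs $(N,p)$ with $p\nmid N$ for which the spaces remain unirational for every $n$ after adding a line bundle of order $N$. There are seven such pairs, and the only obstruction comes from Hecke eigenvalues of cusp forms. The parametrisations are built from moving Artin--Schreier covers of the affine line. We also give a criterion for the existence of suitable covers in terms of the $\ell$-adic Fourier transform.
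\end{abstract}

\tableofcontents

\section{Introduction}

In this article we answer Sawin's question \cite[Question 3.3]{Sa19} whether there is a characteristic $p$ in which the moduli space of $n$-pointed curves of genus one is uniruled, or even unirational, for infinitely many $n$.

Fix a prime $p$ and integers $n,N\geq 1$ with $p\nmid N$. Let $\M_{1,n}[N]$ be the coarse moduli space over $\BF_p$ of smooth curves of genus one with $n$ distinct marked points and a line bundle of exact order $N$. It is a geometrically integral variety of dimension $n$. For $N=1$ we write $\M_{1,n}$. A variety is \emph{unirational} if it receives a dominant rational map from a projective space, and the map is allowed to be inseparable.

\begin{theorem}[Unirationality in small characteristic]\label{thm:main}
Let $p\in\{2,3,5,7\}$. Then $\M_{1,n}$ is unirational over $\BF_p$ for every $n\geq 1$.
\end{theorem}

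This is the case $N=1$ of a classification that covers all levels prime to $p$. Divisibility of algebraic integers is always understood in the ring of all algebraic integers.

\begin{theorem}[Unirationality with level structure]\label{thm:level}
For $p\nmid N$ the following are equivalent.
\begin{enumerate}
\item $\M_{1,n}[N]$ is unirational over $\overline{\BF}_p$ for every $n\geq 1$.
\item $\M_{1,n}[N]$ is uniruled over $\overline{\BF}_p$ for infinitely many $n$.
\item For every $w\geq 3$, all eigenvalues of $T_p$ on the space of cusp forms $S_w(\Gamma_1(N))$ are divisible by $p$.
\item $(N,p)$ is one of $(1,2)$, $(1,3)$, $(1,5)$, $(1,7)$, $(2,3)$, $(2,5)$, $(3,2)$.
\end{enumerate}
\end{theorem}

\subsubsection*{Overview of previous results}

In characteristic zero, $\M_{1,n}$ is rational for $n\leq 10$ by Belorousski \cite{Be98}. For $n\geq 11$ its Kodaira dimension is non-negative by Bini--Fontanari \cite{BF06}, so it is not uniruled. Unirationality for $n\leq 10$ persists in characteristic $p$, but there the Kodaira dimension is no longer an obstruction (see for instance \cite{Sh77}). Building on work of Ekedahl and Esnault, Sawin used Frobenius eigenvalues in its place and proved the following \cite[Theorem 3.2]{Sa19}.

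\begin{theorem}[Sawin]\label{thm:sawin}
If $p>11$ and $n\geq p-2$, or if $p=11$ and $n\geq 11$, then $\M_{1,n}$ is not uniruled over $\overline{\BF}_p$.
\end{theorem}

His proof needs a $p$-ordinary cusp form of level one, and there is none for $p\leq 7$. He suggested that this fact might have a geometric explanation, and observed that a higher-dimensional analogue of Shioda's conjecture on supersingular surfaces \cite{Sh77} would predict unirationality. Theorem \ref{thm:main} confirms the prediction in all four remaining characteristics.

Artin--Schreier covers are a known source of rational points over function fields. In particular, Pries--Ulmer \cite{PU16} used them to obtain abelian varieties of large rank. In our setting the covers have to vary continuously, since we need points in general position.

\subsubsection*{Methods}

We rely on an elementary property of the covers $s^p-s=at$ of the $t$-line. A fibre product of any number of them is a one-dimensional subgroup of a vector group. If it is connected, it is therefore geometrically an affine line again.

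Suppose that a pencil of curves $C_t$ acquires a section over such a cover, and that both the section and the constant $a$ move with a parameter $x$. Taking $n$ independent parameters, we find that the $n$-th fibre power of the pencil is swept out by forms of the affine line. These forms split over a purely inseparable extension \cite{Ru70}, and so the fibre power is unirational. This last step is the classical argument for the unirationality of quasi-elliptic surfaces \cite{Mi77}.

It remains to find a non-isotrivial pencil of genus one of this kind. For odd $p$ and $m=(p-1)/2$, the surface
\[
x^my^p+(1-x)y=t
\]
is birational over the $t$-line to $v^2=4u^{m+1}+4u+t^2$. This pencil has genus one exactly when $p=5$ or $p=7$. There are similar formulas for $p=2$ and $p=3$, and together they cover six of the seven pairs in Theorem \ref{thm:level}.

For the pair $(2,5)$ we construct the sections indirectly. Let $E/\BF_p(t)$ be an elliptic curve and $q$ a power of $p$. For $t\in\BF_q$, let $q+1-b_q(t)$ be the number of $\BF_q$-points of the fibre over $t$ of a minimal Weierstrass model. Fix a non-trivial character $\psi$ of $\BF_p$ and put $\psi_q=\psi\circ\Tr_{\BF_q/\BF_p}$.

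\begin{theorem}\label{thm:fourier-intro}
Let $p$ be odd and let $E/\BF_p(t)$ have non-constant $j$-invariant. Assume that
\begin{equation}\label{eqn:div}
q\ \Big|\ \sum_{t\in\BF_q}b_q(t)\,\psi_q(at)\qquad\text{for all powers $q$ of $p$ and all }a\in\BF_q^\times .
\end{equation}
Then for every $n$ the total space of $E^n$ over the $t$-line is unirational over $\overline{\BF}_p$.
\end{theorem}

The underlying statement is Theorem \ref{thm:fourier}. Condition \eqref{eqn:div} forces the Fourier transform of the cohomology of $E$ to have finite monodromy. By Fourier inversion, $H^1(E)$ then occurs in the cohomology of an Artin--Schreier curve, and Zarhin's theorem turns this into a map of curves. For the pair $(2,5)$ we verify \eqref{eqn:div} with Stickelberger's theorem.

\begin{rmk}
In level one, the divisibility in Theorem \ref{thm:level}(iii) is known from congruences between modular forms (see \cite{Ha79}). The implications (iv)$\Rightarrow$(i)$\Rightarrow$(iii) give it a geometric proof, as suggested by Sawin. We make no claim about his second question \cite[Question 3.4]{Sa19}, which concerns unpointed curves of large genus.
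\end{rmk}

Section \ref{sec:additive} develops additive covers and contains everything needed for Theorem \ref{thm:main}. Section \ref{sec:fourier} proves the Fourier criterion and applies it in characteristic five. Section \ref{sec:forms} treats the obstruction coming from cusp forms, and Section \ref{sec:proof} assembles the proofs of the main theorems.

\section{Additive covers of the affine line}\label{sec:additive}

In this section $k$ is a perfect field of characteristic $p$, and $t$ is the coordinate on $\BA^1$.

\subsection{Preliminaries on Artin--Schreier covers}

Let $L$ be a field of characteristic $p$ with algebraic closure $\overline L$. To a finite $\BF_p$-subspace $\Lambda\subset\overline L$ with basis $a_1,\dots,a_d$ we attach the curve
\[
\Gamma_\Lambda=\{(t,s_1,\dots,s_d)\mid s_j^p-s_j=a_jt\text{ for }1\leq j\leq d\}\subset\BA^{d+1}_{\overline L}.
\]
It is a finite \'etale cover of $\BA^1_{\overline L}$, and up to isomorphism it does not depend on the basis.

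\begin{definition}
A finite \'etale cover $\Gamma\to\BA^1_L$ is \emph{additive with frequency space $\Lambda$} if it becomes isomorphic to $\Gamma_\Lambda\to\BA^1_{\overline L}$ over $\overline L$. An additive cover over $L=k(x)$ is \emph{moving} if no non-zero element of $\Lambda$ is algebraic over $k$.
\end{definition}

\begin{lemma}\label{lemma:line}
If $\Gamma\to\BA^1_L$ is additive, then $\Gamma_{L'}\cong\BA^1_{L'}$ for a finite purely inseparable extension $L'/L$.
\end{lemma}
\begin{proof}
For $a\neq0$ the function $at$ has a simple pole, so it is not of the form $f^p-f$ with $f\in\overline L(t)$. By Artin--Schreier theory, $\Gamma_\Lambda$ is connected. It is also a smooth closed subgroup of $\BG_a^{d+1}$ of dimension one. Hence $\Gamma_\Lambda\cong\BG_a$.

Over the perfect closure of $L$, the smooth compactification of $\Gamma$ thus has genus zero and a single geometric point at infinity. That point is rational, so $\Gamma$ becomes an affine line. The isomorphism is defined over a finite subextension.
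\end{proof}

\begin{lemma}\label{lemma:degree-p}
Let $\alpha,\beta,\gamma\in k(x)$ with $\alpha\beta\neq0$ and $\alpha/\beta^p\notin k$. Then $\alpha y^p+\beta y+\gamma=t$ defines a moving additive cover over $k(x)$, with function field $k(x,y)$.
\end{lemma}
\begin{proof}
Over $\overline{k(x)}$ a translation of $y$ removes $\gamma$. Substitute $y=\lambda s$, where $\lambda^{p-1}=-\beta/\alpha$. The equation becomes $s^p-s=at$ with $a=-1/(\beta\lambda)$. Since $a^{p-1}=-\alpha/\beta^p$, the element $a$ is transcendental over $k$.
\end{proof}

\subsection{Unirationality of fibre powers}

The function field of an additive cover over $k(x)$ is a finite extension of $k(x,t)$. In particular it has transcendence degree one over $k(t)$.

\begin{definition}
A smooth projective geometrically connected curve $C/k(t)$ is \emph{additively covered} if there exist a moving additive cover $\Gamma$ over $k(x)$ and a point of $C$, with values in the function field of $\Gamma$, that is not algebraic over $k(t)$.
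\end{definition}

\begin{proposition}\label{prop:powers}
Let $C/k(t)$ be additively covered. Then for every $n\geq1$ the function field of $C^n$ embeds over $k$ into a rational function field over $k$ in $n+1$ variables.
\end{proposition}
\begin{proof}
Put $L=k(x_1,\dots,x_n)$. Let $\Gamma_i\to\BA^1_L$ be the base change of $\Gamma$ along $x\mapsto x_i$, and let $\Lambda_i\subset\overline L$ be its frequency space. The elements of $\Lambda_i$ are algebraic over $k(x_i)$.

We claim that the sum of the $\Lambda_i$ is direct. Suppose that $a_1+\dots+a_n=0$ with $a_i\in\Lambda_i$. Then $a_i$ is algebraic over $k(x_i)$ and also over $k(x_j:j\neq i)$. It is therefore algebraic over $k$, and it vanishes because $\Gamma$ is moving.

Consequently $\Gamma^{(n)}=\Gamma_1\times_{\BA^1_L}\dots\times_{\BA^1_L}\Gamma_n$ is an additive cover with frequency space $\bigoplus_i\Lambda_i$. By Lemma \ref{lemma:line} it is geometrically integral and becomes an affine line over a finite purely inseparable extension of $L$. Since $k$ is perfect, its function field $\Omega$ satisfies
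\[
\Omega\subset k\big(x_1^{1/p^r},\dots,x_n^{1/p^r},z\big)
\]
for some $r\geq 0$ and a further variable $z$.

The $n$ projections of $\Gamma^{(n)}$ give points $P_1,\dots,P_n\in C(\Omega)$. The field of definition of $P_i$ is transcendental over $k(t)$ and consists of elements algebraic over $k(t,x_i)$. As $t,x_1,\dots,x_n$ are algebraically independent, the field of definition of $(P_1,\dots,P_n)$ has transcendence degree $n$ over $k(t)$. So this point lies over the generic point of $C^n$, and the function field of $C^n$ embeds into $\Omega$.
\end{proof}

\begin{corollary}\label{cor:moduli}
Let $C/k(t)$ be an additively covered curve of genus one with non-constant $j$-invariant. If its Jacobian has a $k(t)$-point of exact order $N$, then $\M_{1,n}[N]$ is unirational over $k$ for every $n\geq1$.
\end{corollary}
\begin{proof}
Spread out $C$ and the torsion point over a dense open subset of $\BA^1_k$. The complement of the diagonals in the $n$-th fibre power maps to $\M_{1,n}[N]$. The induced map from the $t$-line to the irreducible curve $\M_{1,1}[N]$ is dominant, because $j$ is non-constant. Moreover, every $n$-tuple of distinct points on every fibre occurs. So the map to $\M_{1,n}[N]$ is dominant, and its source is unirational by Proposition \ref{prop:powers}.
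\end{proof}

\subsection{Explicit pencils}\label{sub:pencils}

We take $k=\BF_p$. In each of the three constructions below, the first equation defines a moving additive cover by Lemma \ref{lemma:degree-p}. The formulas for $u$ and $v$ define a point of a genus one curve $C/\BF_p(t)$ with values in $\BF_p(x,y)$. We check that $x$ and $y$ are algebraic over $\BF_p(t,u,v)$. This shows that the point is not algebraic over $\BF_p(t)$, so that $C$ is additively covered.

\begin{construction}[Characteristic two]\label{const:2}
Put
\[
t=xy^2+(x^2+x)y,\qquad u=t/y,\qquad v=tx/y .
\]
Then $v^2+uv+tv=t^2x(x+y+1)/y^2=u^3$. We recover $y=t/u$ and $x=v/u$. The elliptic curve
\[
C\colon\ v^2+uv+tv=u^3
\]
has $j=1/(t^3(1+t))$, and $(0,0)$ is a point of order $3$.
\end{construction}

\begin{construction}[Characteristic three]\label{const:3}
Put
\[
t=xy^3+(x^3-x)y-x^4-x^2,\qquad u=xy+x^2,\qquad v=uy .
\]
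Expanding gives $u(y^2-u-1)=xy^3-(2x^3+x)y-x^4-x^2=t$. We recover $y=v/u$, and $x$ is a root of $x^2+yx-u$. After multiplying the identity by $u$, we see that $(u,v)$ lies on
\[
C\colon\ v^2=u^3+u^2+tu .
\]
This elliptic curve has $j=1/(t^2(1-t))$, and $(0,0)$ is a point of order $2$.
\end{construction}

\begin{construction}[Characteristics five and seven]\label{const:57}
Let $m=(p-1)/2$ and put
\[
t=x^my^p+(1-x)y,\qquad u=xy^2,\qquad v=(u^m+1)y+u/y .
\]
Since $x^my^p=u^my$ and $xy=u/y$, we have $t=(u^m+1)y-u/y$. Hence $(u,v)$ lies on
\[
C\colon\ v^2=4u^{m+1}+4u+t^2 .
\]
We recover $y=2u/(v-t)$ and $x=u/y^2$.

For $p=5$, the curve $C$ is the elliptic curve $Y^2=X^3+X+t^2/4$, with $j=1728\cdot 64/(64+27t^4)$. For $p=7$ it is the genus one curve $Y^2=X^4+X+t^2/4$. The binary quartic has invariants $I=3t^2$ and $J=-27$. So the Jacobian is $Y^2=X^3-t^2X+1$, with $j=1728\cdot4t^6/(4t^6-27)$. In both cases $j$ is non-constant.
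\end{construction}

\section{Constructing additive covers by Fourier transform}\label{sec:fourier}

\subsection{Recollection on the Fourier transform}\label{sub:recollection}

Fix a prime $\ell\neq p$, and let $\CL_\psi$ be the Artin--Schreier $\Ql$-sheaf attached to $\psi$. Let $\CF$ be a middle extension sheaf on $\BA^1_{\BF_p}$. Assume that on a dense open set it is lisse, geometrically irreducible of rank at least two, and pure of weight one. By the theory of Deligne and Laumon, in the form given in \cite[Theorem 7.3.8]{Ka90}, its Fourier transform is a sheaf $\CG$ with the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item On a dense open set, $\CG$ is lisse, geometrically irreducible and pure of weight two.
\item The Frobenius trace of $\CG$ at $a\in\BF_q$ is $-\sum_{t\in\BF_q}\Tr(\mathrm{Fr}_q\mid\CF_t)\,\psi_q(at)$.
\item The inverse transform of $\CG$, whose stalk at $t$ is $H^1_c(\BA^1,\CG\otimes\CL_{\psi(-at)})$, is isomorphic to $\CF(-1)$.
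\end{enumerate}
All cohomology groups are taken over algebraically closed fields.

We also use Zarhin's theorem \cite{Za75}. It states that for abelian varieties $A,B$ over a global function field of odd characteristic, the map $\Hom(A,B)\otimes\BQ_\ell\to\Hom_{\Gal}(V_\ell A,V_\ell B)$ is bijective.

\subsection{Divisible Fourier coefficients yield additive covers}

The goal of this subsection is the following result. Together with Proposition \ref{prop:powers} it implies Theorem \ref{thm:fourier-intro}.

\begin{theorem}\label{thm:fourier}
Let $p$ be odd and $k=\overline{\BF}_p$. Let $E/\BF_p(t)$ be an elliptic curve with non-constant $j$-invariant that satisfies \eqref{eqn:div}. Then $E_{k(t)}$ is additively covered.
\end{theorem}

We first find a family of Artin--Schreier covers parametrised by a curve $V$ of arbitrary genus. The group law of $E$ will then allow us to replace $V$ by a rational curve.

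\begin{lemma}\label{lemma:AS-curve}
Under the assumptions of Theorem \ref{thm:fourier}, there are a smooth connected affine curve $V/k$ and a non-constant regular function $a$ on $V$ such that
\[
D=\{(v,s)\in V\times\BA^1\mid s^p-s=a(v)\,t\}
\]
is a geometrically connected curve over $k(t)$ that admits a non-constant $k(t)$-morphism $\phi\colon D\to E$.
\end{lemma}
\begin{proof}
Let $\CF$ be the middle extension to $\BA^1$ of $H^1(E,\Ql)$. It is pure of weight one on its lisse locus and has trace function $b_q$. Since $j$ is non-constant, its geometric monodromy is Zariski dense in $\SL_2$ \cite[Lemme 3.5.5]{De80}. So Subsection \ref{sub:recollection} applies. Let $U\subset\BG_m$ be a dense open set on which $\CG$ is lisse and pure.

\medskip
\underline{Step 1: finite monodromy.} We follow Katz's criterion \cite[\S8.14]{Ka90}. By (F2) and \eqref{eqn:div}, the traces of all powers of all Frobenius elements on $\CG(1)|_U$ lie in $\BZ[\zeta_p]$. Hence the Frobenius eigenvalues are algebraic integers of bounded degree. By (F1) all their conjugates have absolute value one, so they are roots of unity of bounded order. By Chebotarev's theorem, the eigenvalues of every element of the Zariski closure of the arithmetic monodromy group are roots of unity of bounded order. Its identity component is thus unipotent. As the representation is irreducible, that component is trivial.

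Choose a connected finite \'etale cover $a\colon V\to U$ on which $\CG(1)$ becomes constant, and let $k_0$ be the field of constants of $V$. By irreducibility, $\CG(1)|_{U_{k_0}}$ is a direct summand of the direct image of $\Ql$ under $V\to U_{k_0}$.

Define $D$ over $K=k_0(t)$ by the equation in the statement. If $D$ were geometrically disconnected, then $V_{\overline K}\to U_{\overline K}$ would factor through the cover $s^p-s=at$. Applying $\Aut(\overline K/k)$, it would then factor through $s^p-s=a(t+c)$ for every $c\in k$. This is impossible, as these include infinitely many distinct covers.

\medskip
\underline{Step 2: Fourier inversion.} We obtain surjections of representations of the absolute Galois group of $K$,
\[
H^1_c(D,\Ql)\to H^1_c(V,\CL_{\psi(-at)})\to H^1_c(U,\CG(1)\otimes\CL_{\psi(-at)})\to H^1_c(\BA^1,\CG(1)\otimes\CL_{\psi(-at)}).
\]
The first two are projections onto direct summands. The third is surjective because $\BA^1\setminus U$ is finite. By (F3) the last term is $H^1(E,\Ql)$.

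Over a finite purely inseparable extension $K'/K$ the curve $D$ has a smooth compactification $\overline D$. This extension does not change the Galois group. The map $H^1_c(D,\Ql)\to H^1(\overline D,\Ql)$ is surjective, and the Galois group acts on its kernel through a finite quotient. This kernel therefore maps to zero in $H^1(E,\Ql)$. We get a surjection $H^1(\overline D,\Ql)\to H^1(E,\Ql)$.

\medskip
\underline{Step 3: the morphism.} By Zarhin's theorem and duality, there is a non-zero homomorphism over $K'$ from the Jacobian of $\overline D$ to $E$. Choose a divisor $Z$ on $\overline D$ of degree $e>0$, defined over $K'$. The image of $P\mapsto[eP-Z]$ generates the Jacobian, so the composite $\phi'\colon\overline D\to E$ is non-constant. Multiplication by $p^r$ on $E$ factors through the $r$-th relative Frobenius. Hence $\phi=[p^r]\circ\phi'$ is defined over $K$ for large $r$. Finally, we extend scalars from $k_0$ to $k$.
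\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Take $V$, $a$ and $\phi$ from Lemma \ref{lemma:AS-curve}. On the smooth compactification of $V$, choose a reduced effective divisor of large degree that contains exactly one pole of $a$. By Riemann--Roch it is the polar divisor of a function $x\in k(V)$. Put $L=k(x)$. The extension $k(V)/L$ is separable, and the place $x=\infty$ splits completely in it. Let $\sigma_1,\dots,\sigma_d$ be the $L$-embeddings of $k(V)$ into a separable closure $L^s$, and put $a_j=\sigma_j(a)$.

We claim that no non-trivial $\BF_p$-linear combination of the $a_j$ lies in $k$. Fix an extension of the place $x=\infty$ to $L^s$. Exactly one of the $a_j$ has a pole there, say $a_1$. Since $\Gal(L^s/L)$ permutes the $\sigma_j$ transitively, any non-trivial combination in $k$ is conjugate to one in which $a_1$ has a non-zero coefficient. Such a combination has a pole, which proves the claim.

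Define $\Gamma\to\BA^1_L$ by Weil restriction: for an $L$-algebra $R$, let
\[
\Gamma(R)=\{(t,s)\in R\times(R\otimes_Lk(V))\mid s^p-s=t\otimes a\}.
\]
Over $L^s$ this is the curve $s_j^p-s_j=a_jt$, $1\leq j\leq d$. By the claim, $\Gamma$ is a moving additive cover.

We view $\phi$ as a point of $E$ with values in the function field $k(V)(s)$ of $D$. Extend $\sigma_j$ to a $k(t)$-embedding $k(V)(s)\to L^s(\Gamma)$ by $s\mapsto s_j$. The group $\Gal(L^s/L)$ permutes these embeddings, so that
\[
Q=\sum_{j=1}^d\sigma_j(\phi)\in E(L(\Gamma)).
\]

It remains to show that $Q$ is not algebraic over $k(t)$. Suppose that it is. Let $\tau$ be the automorphism of $L^s(\Gamma)$ over $L^s(t)$ that adds $1$ to $s_1$ and fixes the other $s_j$. Then
\[
\tau(Q)-Q=\sigma_1\big(\phi(v,s+1)-\phi(v,s)\big)
\]
is algebraic over $k(t)$ too. Hence the morphism $\phi(v,s+1)-\phi(v,s)$ from $D$ to $E$ is a constant $c$. Iterating $p$ times gives $pc=0$. Thus $[p]\circ\phi$ is invariant under $s\mapsto s+1$ and descends to a non-constant morphism $V_{k(t)}\to E$. Then $E$ is an isogeny factor of an abelian variety defined over $k$, which forces $j(E)\in k$. This is a contradiction.
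\end{proof}

\subsection{A character sum in characteristic five}

Let $p=5$ and consider
\begin{equation}\label{eqn:E5}
E\colon\ y^2=x^3+x-t^3-t .
\end{equation}
Its $j$-invariant $1728\cdot4/(4+27(t^3+t)^2)$ is non-constant, and $(t,0)$ is a point of order $2$. The invariant $c_4$ is a non-zero constant, so the equation is minimal over $\BA^1$. With $\chi$ the quadratic character of $\BF_q$, the sum in \eqref{eqn:div} equals $-S(a)$, where
\[
S(a)=\sum_{x,t\in\BF_q}\chi(x^3+x-t^3-t)\,\psi_q(at).
\]

\begin{proposition}\label{prop:five}
For all $q=5^f$ and $a\in\BF_q^\times$, the sum $S(a)$ is divisible by $q$.
\end{proposition}

Following the method of Ax \cite{Ax64}, we will reduce this to an inequality for digit sums. We prove the inequality first, by tracking cyclic carries as in \cite{HX01}.

\begin{lemma}[Key Lemma]\label{lemma:key}
Let $q=5^f$, and let $\alpha,\alpha',\beta,\beta',\mu\in\{0,\dots,q-1\}$ be such that
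\[
B=\tfrac{q-1}{2}+\alpha+\alpha'+\beta+\beta',\qquad X=3\alpha+\alpha',\qquad T=3\beta+\beta'+\mu
\]
are divisible by $q-1$. Let $\Sigma$ be the sum of all base $5$ digits of $\alpha,\alpha',\beta,\beta',\mu$. Then $\Sigma\geq2f$. If $X$ and $T$ are both non-zero, then $\Sigma\geq6f$.
\end{lemma}
\begin{proof}
Write $\alpha=\sum_{i=0}^{f-1}\alpha_i5^i$ in base $5$, and likewise for the other four numbers. Indices are read modulo $f$. All digits of $(q-1)/2$ are equal to $2$. Put
\[
X_i=\frac1{q-1}\sum_{j=0}^{f-1}5^j(3\alpha_{i+j}+\alpha'_{i+j}),
\]
and define $B_i$ and $T_i$ in the same way from $B$ and $T$. A cyclic shift of the digits multiplies a number by a power of $5$ modulo $q-1$, so these are integers. The definitions give
\begin{align}
2+\alpha_i+\alpha_i'+\beta_i+\beta_i'&=5B_{i+1}-B_i,\label{eqn:B}\\
3\alpha_i+\alpha_i'&=5X_{i+1}-X_i,\label{eqn:X}\\
3\beta_i+\beta_i'+\mu_i&=5T_{i+1}-T_i,\label{eqn:T}
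\end{align}
as well as the bounds
\[
B_i\geq1,\qquad X_i\leq4,\qquad T_i\leq5,\qquad X_i\leq3\big(B_i-\tfrac12\big).
\]
Summing \eqref{eqn:B} yields $\Sigma=\sum_i(4B_i-2+\mu_i)\geq2f$.

Now let $X$ and $T$ be non-zero, so that $X_i,T_i\geq1$ for all $i$. In particular $B_i=1$ implies $X_i=1$. With
\[
e_i=4B_{i+1}+\mu_i-8
\]
we have $\Sigma-6f=\sum_ie_i$. If $B_{i+1}\geq2$, then $e_i\geq\mu_i\geq0$. So we may assume that some $B_i$ equals $1$.

Consider an index $i$ with $B_{i+1}=1$. Equations \eqref{eqn:B} and \eqref{eqn:X} read
\[
\alpha_i+\alpha'_i+\beta_i+\beta_i'=3-B_i,\qquad 3\alpha_i+\alpha_i'=5-X_i\geq1 .
\]
Hence $B_i\leq2$. If $B_i=1$, then $3\alpha_i+\alpha_i'=4$ and so $\alpha_i+\alpha_i'\geq2$. If $B_i=2$, then $\alpha_i+\alpha_i'=1$ and $X_i\in\{2,4\}$. In both cases $\beta_i=\beta_i'=0$. Equation \eqref{eqn:T} now gives $5T_{i+1}=T_i+\mu_i\leq9$, so
\begin{equation}\label{eqn:deficit}
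T_{i+1}=1\qquad\text{and}\qquad e_i=1-T_i .
\end{equation}
In particular $X_i=T_i=1$ at every index with $B_i=1$.

Cut the cycle of indices into blocks $r,\dots,s$ with $B_r=B_{s+1}=1$ and $B_i\geq2$ for $r<i\leq s$. We show that the $e_i$ have non-negative sum over each block. If $r=s$, this sum is zero by \eqref{eqn:deficit}. If $r<s$, then $B_s=2$ and $X_s\in\{2,4\}$, and we must prove that
\begin{equation}\label{eqn:block}
\sum_{r\leq i<s}e_i\geq T_s-1 .
\end{equation}

\underline{First case:} $B_i\geq3$ for some $r<i\leq s$. Then $e_{i-1}\geq4\geq T_s-1$, and the other terms are non-negative.

\medskip
\underline{Second case:} $B_i=2$ for all $r<i\leq s$. Then $e_i=\mu_i$ for $r\leq i<s$. Adding \eqref{eqn:B}, \eqref{eqn:X} and \eqref{eqn:T} modulo $2$ and summing over $i$ gives
\[
\sum_{r\leq i<s}\mu_i\equiv(B_s+X_s+T_s)-(B_r+X_r+T_r)\equiv T_s-1\pmod 2 .
\]
This proves \eqref{eqn:block} if $T_s\leq2$. For the remaining values put $Z_i=X_i+T_i$. For $r\leq i<s$ the three equations give
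\[
5Z_{i+1}\leq Z_i+3(\alpha_i+\alpha_i'+\beta_i+\beta_i')+\mu_i=Z_i+24-3B_i+\mu_i .
\]
We have $(Z_r,B_r)=(2,1)$, and $B_i=2$ for $r<i\leq s$. As $\mu_i\leq4$, induction on $i$ shows that $5Z_{i+1}\leq23+\mu_i$ and $Z_{i+1}\leq5$. Since $X_s\geq2$, we get $T_s\leq3$. If $T_s=3$, then $Z_s=5$, and therefore $\mu_{s-1}\geq2$. This proves \eqref{eqn:block}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:five}]
We work in $\BZ_5[\zeta_{q-1},\zeta_5]$ with the valuation $\nu$ normalised by $\nu(5)=1$. Since $S(a)\in\BZ[\zeta_5]$ and there is only one prime above $5$ in this ring, it is enough to show that $\nu(S(a))\geq f$.

Let $\omega$ be the Teichm\"uller lift on $\BF_q$, with the convention $0^0=1$. There is a unique expansion
\[
\psi_q(z)=\sum_{j=0}^{q-1}c_j\,\omega(z)^j\qquad(z\in\BF_q).
\]
By Stickelberger's theorem, $4\nu(c_j)$ is the base $5$ digit sum of $j$ (see \cite{Ax64}). The quadratic Gauss sum $G$ has valuation $f/2$, and
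\[
G\cdot S(a)=\sum_{b,x,t\in\BF_q}\omega(b)^{(q-1)/2}\,\psi_q(bx^3)\,\psi_q(bx)\,\psi_q(-bt^3)\,\psi_q(-bt)\,\psi_q(at).
\]
Expand the five additive characters, with exponents $\alpha,\alpha',\beta,\beta',\mu$ in this order. In the notation of Lemma \ref{lemma:key}, each resulting term is a unit multiple of
\[
c_\alpha c_{\alpha'}c_\beta c_{\beta'}c_\mu\sum_b\omega(b)^B\sum_x\omega(x)^X\sum_t\omega(t)^T .
\]
It vanishes unless $q-1$ divides $B$, $X$ and $T$. If $X=0$ or $T=0$, one of the three sums equals $q$, so the term has valuation at least $f+\Sigma/4\geq3f/2$. Otherwise its valuation is $\Sigma/4\geq3f/2$. Hence $\nu(G\cdot S(a))\geq3f/2$, as required.
\end{proof}

\section{Obstructions from cusp forms}\label{sec:forms}

\subsection{Hecke eigenvalues obstruct uniruledness}

We use Sawin's obstruction \cite[Corollary 1.7]{Sa19}. It says that if $Z/\BF_p$ is a geometrically integral variety of dimension $d$ that is uniruled over $\overline{\BF}_p$, then every Frobenius eigenvalue on $H^d_c(Z,\BQ_\ell)$ divides $p^{d-1}$. The next proposition adapts the argument of \cite[\S2]{Sa19} to level $N$. We state it for eigenvalues that are not divisible by $p$, rather than for ordinary ones, because the pairs $(4,3)$ and $(5,2)$ will be excluded by non-ordinary forms.

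\begin{proposition}\label{prop:obstruction}
Let $w\geq3$, and suppose that $T_p$ has an eigenvalue $\lambda$ on $S_w(\Gamma_1(N))$ that is not divisible by $p$. Then $\M_{1,n}[N]$ is not uniruled over $\overline{\BF}_p$ for any $n\geq w-1$.
\end{proposition}
\begin{proof}
Choose a multiple $M\geq3$ of $N$ that is prime to $p$. Let $\CE\to Y$ be the universal elliptic curve over $\BF_p$ with a basis $(P_1,P_2)$ of its $M$-torsion. Let $H\subset\GL_2(\BZ/M)$ be the stabiliser of $(M/N)P_1$. The quotient $Z=\CE^{w-2}/H$ of the fibre power is birational to $\M_{1,w-1}[N]$.

Since $Y$ is an affine curve, the Leray spectral sequence with compact supports for $\CE^{w-2}\to Y$ degenerates. So $H^{w-1}_c(Z,\BQ_\ell)$ has the subquotient $H^1_c(Y,\Sym^{w-2}\mathcal{H})^H$, where $\mathcal{H}$ is the relative $H^1$ of $\CE$. By Deligne \cite{De69}, the Frobenius eigenvalues on this space include, up to roots of unity, the two roots $\rho_1,\rho_2$ of
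\[
z^2-\lambda z+\varepsilon p^{w-1},
\]
where $\varepsilon$ is a root of unity. If $Z$ were uniruled, both roots would divide $p^{w-2}$. Their product is $\varepsilon p^{w-1}$, so both would be divisible by $p$. Then so would $\lambda=\rho_1+\rho_2$. This settles the case $n=w-1$.

For $n>w-1$, consider the forgetful map to $\M_{1,w-1}[N]$. A general point of the target has no non-trivial automorphisms. This is clear for $N\geq3$, while for $N\leq2$ the weight is even and hence $w-1\geq3$. A general fibre is therefore an open subset of an abelian variety, and contains no rational curves. So a covering family of rational curves on $\M_{1,n}[N]$ would project to one on $\M_{1,w-1}[N]$, which we have excluded.
\end{proof}

\subsection{Existence of obstructing cusp forms}

\begin{proposition}\label{prop:forms}
If $p\nmid N$ and $(N,p)$ is not listed in Theorem \ref{thm:level}(iv), then for some $w\geq3$ the operator $T_p$ has an eigenvalue on $S_w(\Gamma_1(N))$ that is not divisible by $p$.
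\end{proposition}
\begin{proof}
\underline{First case:} $p\geq11$. There is a $p$-ordinary cusp form of level one, and we view it as a form of level $N$. For $p>11$ it exists in weight $p-1$ by \cite[Proposition 3.1]{Sa19}. For $p=11$ we take $\Delta$, as $\tau(11)=534612\equiv1\pmod{11}$.

\medskip
\underline{Second case:} $N\geq5$ and $(N,p)\neq(5,2)$. We use the link between forms of weight $p+1$ and differentials with supersingular poles, which goes back to Serre. Let $X=X_1(N)$ over $\overline{\BF}_p$. The Hasse invariant $A$ has weight $p-1$ and $q$-expansion $1$. It has simple zeros at the supersingular points, and their number is
\[
\frac{p-1}{24}\,N^2\prod_{l\mid N}(1-l^{-2}),
\]
where $l$ runs over primes \cite[\S12.4]{KM85}. This equals $p-1$ for $N=5,6$ and is at least $2(p-1)$ for $N\geq7$. Under our assumptions there are thus two distinct supersingular points $z_1,z_2$.

The group of $\overline{\BF}_p$-points of the Jacobian of $X$ is divisible by $p$. So there is a function $h$ whose divisor is congruent to $z_1-z_2$ modulo $p$. The differential $dh/h$ has simple poles at $z_1$ and $z_2$ and no other poles. Under the Kodaira--Spencer isomorphism, $g=A\cdot dh/h$ is a non-zero cusp form of weight $p+1$ over $\overline{\BF}_p$.

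Write $g=\sum c_iq^i$. Since $dh/h$ is fixed by the Cartier operator, we have $c_{pi}=c_i^p$. Modulo $p$ the operator $T_p$ sends $\sum c_iq^i$ to $\sum c_{pi}q^i$, so no power of $T_p$ kills $g$. For $N\geq5$ and weight at least two, the space of cusp forms over $\overline{\BF}_p$ is obtained from the one over $\BZ[1/N]$ by base change \cite[\S12.3]{DI95}. Hence the characteristic polynomial of $T_p$ on $S_{p+1}(\Gamma_1(N))$ has a non-zero root modulo $p$, and some eigenvalue is not divisible by $p$.

\medskip
\underline{Third case:} the remaining pairs $(2,7)$, $(3,5)$, $(3,7)$, $(4,5)$, $(4,7)$, $(5,2)$ and $(4,3)$. Write $\eta_d=\eta(dz)$. The spaces $S_8(\Gamma_1(2))$, $S_6(\Gamma_1(3))$ and $S_6(\Gamma_1(4))$ are one-dimensional, with generators
\begin{align*}
\eta_1^8\eta_2^8&=q-8q^2+12q^3+64q^4-210q^5-96q^6+1016q^7+\cdots,\\
\eta_1^6\eta_3^6&=q-6q^2+9q^3+4q^4+6q^5-54q^6-40q^7+\cdots,\\
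\eta_2^{12}&=q-12q^3+54q^5-88q^7+\cdots .
\end{align*}
The coefficients of $q^5$ and $q^7$ settle the first five pairs.

For $(5,2)$, let $\varepsilon$ be the character modulo $5$ with $\varepsilon(2)=\sqrt{-1}$. The cusp forms of weight $5$, level $5$ and character $\varepsilon$ form a one-dimensional space. It is spanned by the product of $\eta_1^4\eta_5^4=q-4q^2+\cdots$ and the weight one Eisenstein series $1+(3-\sqrt{-1})q+\cdots$. The eigenvalue of $T_2$ is $-1-\sqrt{-1}$, which is not divisible by $2$.

For $(4,3)$, put $\theta=\sum_{i\in\BZ}q^{i^2}$ and
\[
g_5=\eta_1^4\eta_2^2\eta_4^4=q-4q^2+16q^4-14q^5+O(q^7),\qquad F=\eta_4^8/\eta_2^4=q+4q^3+6q^5+O(q^7).
\]
The two-dimensional space $S_7(\Gamma_1(4))$ has the basis
\begin{align*}
f_1=g_5(\theta^4-4F)&=q+8q^3-64q^4+10q^5+256q^6+\cdots,\\
f_2=g_5F&=q^2-4q^3+4q^4-8q^6+\cdots .
\end{align*}
The coefficients of $q^3$ and $q^6$ give $T_3f_1=8f_1+256f_2$ and $T_3f_2=-4f_1-8f_2$. The determinant of $T_3$ is $960$, which is not divisible by $9$. So the eigenvalues are not both divisible by $3$.
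\end{proof}

\section{The proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $p\in\{2,3,5,7\}$, Subsection \ref{sub:pencils} provides an additively covered genus one curve over $\BF_p(t)$ with non-constant $j$-invariant. Apply Corollary \ref{cor:moduli} with $k=\BF_p$ and $N=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
A unirational variety of positive dimension is uniruled, so (i) implies (ii). Proposition \ref{prop:obstruction} shows that (ii) implies (iii), and Proposition \ref{prop:forms} shows that (iii) implies (iv).

Assume (iv). For $N=1$, statement (i) follows from Theorem \ref{thm:main}. For $(3,2)$ and $(2,3)$ it follows, even over $\BF_p$, from Corollary \ref{cor:moduli} applied to Constructions \ref{const:2} and \ref{const:3}. For $(2,5)$ we use the curve \eqref{eqn:E5}. It satisfies \eqref{eqn:div} by Proposition \ref{prop:five}, so it is additively covered over $\overline{\BF}_5(t)$ by Theorem \ref{thm:fourier}. It has non-constant $j$-invariant and a rational point of order $2$, and Corollary \ref{cor:moduli} gives (i).
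\end{proof}

\end{document}
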